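\documentclass[a4paper,11pt,english]{smfart}
\usepackage{amsfonts,amsmath,amssymb,hyperref,smfthm}
\theoremstyle{plain}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\title[Gibbs measure for the periodic CSS equation]{Gibbs measure for the periodic Chern-Simons-Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\begin{abstract}
We construct a Gibbs measure for the Chern-Simons-Schr\"odinger equation on the two dimensional torus for every coupling below the self-dual one, and we show that the partition function diverges above it. In particular the gauge field stabilises an attractive quartic interaction, for which no Gibbs measure exists without it. The magnetic energy needs no counterterm, and the measure is singular with respect to the free field. The proof extends the Wiener chaos argument which Thomann and Tzvetkov devised for the derivative Schr\"odinger equation.
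\end{abstract}
\subjclass{35Q55 ; 37K05 ; 60H30 ; 81T08}
\keywords{Chern-Simons-Schr\"odinger equation, Gibbs measure, Wiener chaos, self-duality}
\maketitle
\mainmatter

\section{Introduction}

Let $\T^2=(\R/2\pi\Z)^2$, and write $\int$ for the integral against the Lebesgue measure of total mass one. This article deals with the statistical mechanics of the Chern-Simons-Schr\"odinger equation in the Coulomb gauge
\begin{equation}\label{CSS}
\left\{
\begin{aligned}
&i\partial_tu+(\nabla-i\beta A)^2u=A_0u-2g|u|^2u,\qquad (t,x)\in\R\times\T^2,\\
&A=A(u)=\nabla^\perp\Delta^{-1}|u|^2,\\
&A_0=2\beta\,\Delta^{-1}\curl\big(J(u)-\beta A|u|^2\big),\qquad J(u)=\im(\ov u\,\nabla u).
\end{aligned}
\right.
\end{equation}
Here $\beta\neq0$ and $g$ are real numbers, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\Delta^{-1}$ vanishes on constants. Thus $A$ has zero mean, zero divergence, and $\curl A=|u|^2-\int|u|^2$. On the plane, \eqref{CSS} is the model of Jackiw and Pi \cite{JP}. Its energy also describes a gas of almost bosonic anyons \cite{LR,ALN}. We refer to \cite{BBS,LST,LS} for the Cauchy problem.

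Our motivation is the following. For $\beta=0$ and $g>0$, equation \eqref{CSS} is the focusing cubic Schr\"odinger equation, and Brydges and Slade \cite{BS} proved that it has no Gibbs measure, even with a cut-off on the renormalised mass. The magnetic self-interaction has the same scaling as the quartic term. One may therefore ask whether a Gibbs measure exists for $\beta\neq0$, and for which $g$.

Smooth solutions of \eqref{CSS} conserve

$\bullet$ the mass $\int|u|^2$,

$\bullet$ the energy
\[
H(u)=\int|\nabla u-i\beta A(u)u|^2-g\int|u|^4=\int|\nabla u|^2+V(u),
\]
where
\begin{equation}\label{defV}
V(u)=-2\beta\int A(u)\cdot J(u)+\beta^2\int|A(u)|^2|u|^2-g\int|u|^4 .
\end{equation}
The Hamiltonian structure is recalled in the appendix. With $\nabla_j=\partial_j-i\beta A_j$, an integration by parts gives the Bogomolny identity
\begin{equation}\label{Bog}
\int|\nabla u-i\beta Au|^2=\int|\nabla_1u\pm i\nabla_2u|^2\pm\beta\int(\curl A)\,|u|^2,
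\end{equation}
which singles out the \emph{self-dual} coupling $g=|\beta|$.

\subsection{Definition of the measure for \eqref{CSS}}

Set $\la n\ra=(1+|n|^2)^{1/2}$. Let $(g_n)_{n\in\Z^2}$ be independent complex Gaussians with density $\pi^{-1}e^{-|z|^2}$. The free field $\mu$ is the law of
\[
\sum_{n\in\Z^2}\frac{g_n}{\la n\ra}\,e^{in\cdot x}.
\]
It is carried by $H^{-s}(\T^2)$ for every $s>0$. Let $\Pi_N$ be the projector on the space $E_N$ spanned by the $e^{in\cdot x}$ with $|n|\le N$, and write $u_N=\Pi_Nu$. The marginal of $\mu$ on $E_N$ has a density proportional to $\exp(-\|u_N\|_{H^1}^2)$. For an integer $N\geq1$ we put
\[
\sigma_N=\sum_{|n|\le N}\frac1{\la n\ra^2},\qquad \rho_N(u)=|u_N|^2-\sigma_N,\qquad m_N(u)=\int\rho_N(u).
\]
We Wick order the last term of \eqref{defV}, and only this one:
\[
V_N(u)=V(u_N)+4g\sigma_N\int|u_N|^2-2g\sigma_N^2 .
\]
Fix $\kappa\in\R$ and a continuous function $\chi:\R\to[0,1]$, not identically zero, which vanishes on $[\kappa,+\infty)$. We define
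\begin{equation}\label{defnu}
Z_N=\int\chi(m_N(u))\,e^{-V_N(u)}\dd\mu(u),\qquad \dd\nu_N=Z_N^{-1}\chi(m_N)\,e^{-V_N}\dd\mu .
\end{equation}
The number $Z_N$ is finite, and it is positive for large $N$. The measure $\nu_N$ is invariant under the Galerkin approximation of \eqref{CSS} (Proposition \ref{prop.inv}).

\subsection{Statement of the main results}

\begin{theo}\label{thm1}
Let $\beta\ne0$ and $g<|\beta|$. Then $Z_N$ converges to a limit $Z\in(0,\infty)$, and $\nu_N$ converges weakly to a probability measure $\nu$ on $H^{-s}(\T^2)$, for every $s>0$.

More precisely, there exist a nonnegative $G\in L^1(\dd\mu)$ and a measurable map $\Theta$ with values in $\bigcap_{s<1}H^s(\T^2)$ such that $\nu$ is the image of $Z^{-1}G\,\dd\mu$ under $w\mapsto w+\Theta(w)$. The measures $\nu$ and $\mu$ are mutually singular.
\end{theo}

The condition on $g$ is sharp, up to the endpoint.

\begin{theo}\label{thm2}
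Let $\beta\neq0$ and $g>|\beta|$. Then there is $c>0$ such that $Z_N\ge e^{cN^2}$ for all large $N$.
\end{theo}

\begin{rema}
We do not decide the case $g=|\beta|$, and we do not construct a flow of \eqref{CSS} on the support of $\nu$.

Since $\Pi_N$ is not gauge covariant, one may wish to add to $V_N$ a finite counterterm $b\int|A(u_N)|^2$ with $b\in\R$. Both theorems remain true for every $b$. Indeed the increments of this term are estimated in Lemma \ref{lem.II}, and it is smaller than the error in Lemma \ref{lem.low}.
\end{rema}

To our knowledge, no Gibbs measure was known for \eqref{CSS}, for any value of $g$. When $\beta=0$, the defocusing measure is the classical $\Phi^4_2$ measure, which is absolutely continuous with respect to $\mu$; see \cite{B96,DNY} for its dynamics. Focusing measures go back to \cite{LRS,B94}, and the one dimensional threshold is found in \cite{OSoT}. In two dimensions, the obstruction of \cite{BS} holds for every $g>0$ (see also \cite{OSeT}). It has been avoided by smoothing the interaction \cite{B97}, or by letting the coupling tend to zero with the cut-off \cite{GOTT}. In Theorem \ref{thm1} the quartic term is local and has a fixed strength.

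Our starting point is the work of Thomann and Tzvetkov \cite{TT} on the derivative Schr\"odinger equation on the circle. Its energy also contains a quartic term with one derivative, which has no deterministic meaning on the support of the Gaussian measure. They separate the paired frequencies from the unpaired ones, use a symmetry for the former and Wiener chaos estimates for the latter. Then, as in \cite{B94,Tz}, they cut the field at a frequency which depends on the size of the deviation, and control the low modes with the mass. We keep this scheme, and we have to overcome two further difficulties.

First, the paired part of $\int A\cdot J$ vanishes, but the unpaired part has a variance of order $\log N$, and the sextic term diverges too. These two divergences compensate each other after a triangular change of variables, and we apply the argument of \cite{TT} to what is left. A compensation of this kind is familiar in the abelian Higgs model \cite{BFS}, where $A$ is an independent field. The idea of shifting the free field to describe a singular measure comes from Barashkov and Gubinelli \cite{BG}; see also \cite{Br,OOT}.

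Second, the problem is mass critical, and a bound on $m_N$ does not make the mass of a concentrated profile small. Hence we cannot afford to lose any constant in the exponent. We use Borell's inequality, in the manner of \cite{FO}, to reduce the integrability of the density to a lower bound on $H$, which follows from \eqref{Bog}.

\subsection{Notations and structure of the paper}

\begin{enonce*}{Notations}
We write $a\lesssim b$ for $a\le Cb$, where $C$ never depends on the frequency parameters $N,M,K$. We set $D=-i\nabla$, $\|\cdot\|_p=\|\cdot\|_{L^p(\T^2)}$, and $\la u,v\ra_{H^1}=\sum\la n\ra^2\wh u(n)\ov{\wh v(n)}$.

For an integer $N\ge2$, $N'$ is the largest power of $2$ strictly smaller than $N$, and
\[
P_N=\Pi_N-\Pi_{N'},\qquad \tau_N=\sigma_N-\sigma_{N'},\qquad \D_N=\{N\}\cup\{2^j:\ 2\le2^j<N\}.
\]
Thus $\Pi_N=\Pi_1+\sum_{M\in\D_N}P_M$. We also put $P_1=\Pi_1$. We set $s_0=\frac{99}{100}$, and $\eps\in(0,\frac1{200}]$ is a small number which is fixed in Section \ref{Section4}. We use the standard product law
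\begin{equation}\label{prod}
\|f_1f_2\|_{H^{s_1+s_2-1}}\lesssim\|f_1\|_{H^{s_1}}\|f_2\|_{H^{s_2}}\qquad(s_1,s_2<1,\ \ s_1+s_2>0).
\end{equation}
\end{enonce*}

Section \ref{Section2} collects the Gaussian estimates. Section \ref{Section3} introduces the change of variables and studies the logarithm of the resulting density. Theorem \ref{thm1} is proved in Section \ref{Section4}, and Theorem \ref{thm2} in Section \ref{Section5}. The appendix concerns the truncated flow.

\section{Preliminaries: some stochastic estimates}\label{Section2}

\subsection{Large deviation estimates}

\begin{lemm}\label{lem.Borell}
Let $\mathcal G\subset H^{-1}$ be a compact set with $\mu(\mathcal G)\ge\frac12$, and let
\[
d(w)=\inf\big\{\|\xi\|_{H^1}\,:\,w-\xi\in\mathcal G\big\}.
\]
Then $\mu(d>t)\le e^{-t^2}$ for all $t\ge0$, and $\exp(d^2-d^{3/2})\in L^1(\dd\mu)$.
\end{lemm}

\begin{proof}
Borell's inequality \cite{Bor} states that, if $B$ is the unit ball of the Cameron-Martin space and $\Phi$ is the standard normal distribution function, then $\mu(\mathcal G+rB)\geq\Phi(r)$. The Cameron-Martin norm of $\mu$ is $\sqrt2\,\|\cdot\|_{H^1}$, so that $\mu(d>t)\le1-\Phi(\sqrt2\,t)\le e^{-t^2}$. The second claim follows from the convergence of $\sum_j\exp\big((j+1)^2-j^{3/2}-j^2\big)$.
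\end{proof}

We will also use the following consequence of $\sup_N x_N^p\le\sum_N x_N^p$. If $\|Y_N\|_{L^p(\dd\mu)}\le C_pN^{\theta}$ for every $p<\infty$, then
\begin{equation}\label{BC}
\sup_NN^{-\theta'}|Y_N|<\infty\quad\mu\text{-a.s.},\qquad\text{for every }\theta'>\theta .
\end{equation}

\subsection{Wiener chaos estimates}

Let $Q$ be a polynomial of degree at most $k$ in the $g_n$ and $\ov{g_n}$, with values in a Hilbert space. The Wiener chaos estimate (see \cite[Chapter 5]{Jan}) reads
\begin{equation}\label{hyper}
\|Q\|_{L^p(\dd\mu)}\le(p-1)^{k/2}\|Q\|_{L^2(\dd\mu)},\qquad p\ge2 .
\end{equation}
The next lemma shows that a polynomial rate of convergence survives translations which are slightly too rough to belong to $H^1$.

\begin{lemm}\label{lem.shift}
For $N\geq2$, let $Q_N$ be a real polynomial of degree at most $6$ on $E_N$, with $\|Q_N(u_N)\|_{L^2(\dd\mu)}\lesssim N^{-1/5}$. Then there is a $\mu$-a.s.\ finite function $Y$ such that, for all $N\geq2$ and all $\Theta\in H^{s_0}$,
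\[
|Q_N(w_N+\Theta_N)|\le Y(w)\,N^{-1/10}\big(1+\|\Theta\|_{H^{s_0}}\big)^6 .
\]
\end{lemm}

\begin{proof}
Let $Y_N(w)$ be the sum over $0\le j\le6$ of the Hilbert-Schmidt norms of the $j$-th differential of $Q_N$ at $w_N$, where $E_N$ carries the $H^1$ norm. Expanding $Q_N$ in Hermite polynomials, we get $\|Y_N\|_{L^2(\dd\mu)}\lesssim\|Q_N\|_{L^2(\dd\mu)}$, with a constant independent of the dimension. By \eqref{hyper} and \eqref{BC}, $\sup_NN^{1/6}Y_N$ is a.s.\ finite. The Taylor formula gives
\[
|Q_N(w_N+\Theta_N)|\le Y_N(w)\big(1+\|\Theta_N\|_{H^1}\big)^6 .
\]
Finally $\|\Theta_N\|_{H^1}\lesssim N^{1/100}\|\Theta\|_{H^{s_0}}$, and $\frac16-\frac6{100}>\frac1{10}$.
\end{proof}

\begin{lemm}\label{lem.sum}
Let $\delta>0$. For all $r\ge0$ and $k\in\Z^2$,
\[
\sum_{\max(|n|,|n-k|)\ge r}\frac1{\la n\ra^2\la n-k\ra^2}\lesssim(1+r+|k|)^{\delta-2}.
\]
\end{lemm}

\begin{proof}
By symmetry we may assume $|n|\ge|n-k|$. Then $|n|\ge q:=\max(r,|k|/2)$. The terms with $|n-k|\le q$ contribute $O(\la q\ra^{-2}\log(2+q))$. The others contribute at most $\sum_{|l|>q}\la l\ra^{-4}\lesssim\la q\ra^{-2}$.
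\end{proof}

We measure the size of a sample $w$ by
\begin{multline*}
X(w)=\|w\|_{H^{-\eps}}+\sup_{N\geq1}\|\rho_N(w)\|_{H^{-1}}\\
+\sup_{N\geq1}N^{-\eps}\Big(\|w_N\|_\infty+\|\ov{w_N}\,\nabla w_N\|_{H^{-1}}+\|\ov{P_Nw}\,\nabla P_Nw\|_{H^{-1}}\Big).
\end{multline*}

\begin{lemm}\label{lem.X}
\begin{enumerate}
\item For $0<\theta<s\le1$ and $p<\infty$,
\begin{equation}\label{rho}
\|\rho_N-\rho_{N'}\|_{L^p(\dd\mu;H^{-s})}\lesssim N^{-\theta},\qquad\|\rho_N\|_{L^p(\dd\mu;H^{-s})}\lesssim1 .
\end{equation}
\item For $\mu$-a.e.\ $w$, we have $X(w)<\infty$ and $\rho_N(w)$ converges in $H^{-1}$.
\item The law of $m(w)=\lim m_N(w)$ gives positive mass to every nonempty open interval.
\end{enumerate}
\end{lemm}

\begin{proof}
By orthogonality and Lemma \ref{lem.sum}, the $k$-th Fourier coefficient of $\rho_N-\rho_{N'}$ has second moment $O(N^{\delta-2})$. It vanishes for $|k|>2N$. Summing in $k$ and using \eqref{hyper}, we obtain the first bound in \eqref{rho}. The second follows by summation over $\D_N$, and the a.s.\ convergence follows from \eqref{BC}.

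Let $v=w_N$ or $v=P_Nw$. Every Fourier coefficient of $\ov v\,\nabla v$ has second moment at most $\sigma_N$. For the zero mode we use here that $\sum n\la n\ra^{-2}$ vanishes on a symmetric set. Thus $\|\ov v\,\nabla v\|_{L^2(\dd\mu;H^{-1})}\lesssim\log(2N)$. Next, $\|w_N\|_\infty\lesssim N^{2/q}\|w_N\|_q$ for every $q<\infty$, and $w_N(x)$ is a Gaussian of variance $\sigma_N$. Hence $X<\infty$ a.s., by \eqref{hyper} and \eqref{BC}.

Finally, the law of $m_N$ has support $[-\sigma_N,\infty)$, and $\sigma_N\to\infty$. The variable $m-m_N$ is independent of $m_N$ and tends to $0$ in probability. This gives the last claim.
\end{proof}

\section{\texorpdfstring{Study of the sequence $(R_N)_{N\ge1}$}{Study of the sequence RN}}\label{Section3}

We begin with the change of variables. Write $k\succ0$ if $k_1>0$, or if $k_1=0$ and $k_2>0$. For $M\ge2$ we define
\[
a^M(u)=\Pi_{\sqrt M}\,A(u_{M'}),\qquad a^M_+(u)=\sum_{k\succ0}\wh{a^M}(k)\,e^{ik\cdot x}.
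\]
The field $a^M_+$ is divergence free, and $a^M=a^M_++\ov{a^M_+}$. Fix an integer $L\ge2$; its value only matters in Lemma \ref{lem.pos}. We set $S^M=0$ for $M<L$, and
\[
S^M(u)=2\beta\,(1-\Delta)^{-1}P_M\big(a^M_+(u)\cdot DP_Mu\big)\quad\text{for }M\ge L,\qquad S^{\le N}=\sum_{M\in\D_N}S^M .
\]
Order the frequencies $|n|\le N$ as follows: first the ball $|n|\le1$, then the shells $M'<|n|\le M$ for increasing $M\in\D_N$, with the lexicographic order inside each shell. The $n$-th Fourier coefficient of $S^{\le N}(u)$ depends only on the coefficients of $u$ which come strictly before $n$. Therefore $u\mapsto u-S^{\le N}(u)$ is a bijection of $E_N$ which preserves the Lebesgue measure. We write its inverse as $w_N\mapsto w_N+\Theta^N(w)$, so that
\begin{equation}\label{fix}
\Theta^N(w)=S^{\le N}\big(w_N+\Theta^N(w)\big),\qquad\Pi_M\Theta^N=\Theta^M\quad(M\in\D_N).
\end{equation}
Now define the polynomial of degree at most $6$
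\begin{equation}\label{defR}
R_N(u)=\|u_N-S^{\le N}(u)\|_{H^1}^2-\|u_N\|_{H^1}^2-V_N(u),
\end{equation}
with $R_1=-V_1$, and the density
\[
G_N(w)=\chi\big(m_N(w+\Theta^N(w))\big)\exp R_N\big(w+\Theta^N(w)\big).
\]
Changing variables in $E_N$, we obtain for every bounded measurable $F$
\begin{equation}\label{chv}
\int F(u)\,\chi(m_N(u))\,e^{-V_N(u)}\dd\mu(u)=\int F\big(w+\Theta^N(w)\big)\,G_N(w)\,\dd\mu(w).
\end{equation}
We also introduce
\[
U_N(u)=\|S^N(u)\|_{H^1}^2-\beta^2\tau_N\|A(u_{N'})\|_2^2 .
\]
The aim of this section is to prove that the divergences have disappeared from $R_N$.

\begin{prop}\label{prop.cauchy}
For all $N\ge2$,
\[
\|R_N-R_{N'}\|_{L^2(\dd\mu)}+\|U_N\|_{L^2(\dd\mu)}\lesssim N^{-1/5}.
\]
\end{prop}

Together with Lemma \ref{lem.shift}, this gives the following.

\begin{coro}\label{coro}
There is a $\mu$-a.s.\ finite function $Y$ such that, for all $N\ge2$ and $\Theta\in H^{s_0}$,
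\[
|(R_N-R_{N'})(w+\Theta)|+|U_N(w+\Theta)|\le Y(w)\,N^{-1/10}\big(1+\|\Theta\|_{H^{s_0}}\big)^6 .
\]
\end{coro}

In the proof of Proposition \ref{prop.cauchy} we may assume that $N$ is large, and in particular that $N\geq L$. The adjoint of $a^N_+\cdot D$ is $\ov{a^N_+}\cdot D$. Hence
\[
2\re\la S^N(u),u\ra_{H^1}=2\beta\int a^N\cdot J(P_Nu).
\]
The $S^M$, $M\in\D_N$, have disjoint spectra. Consequently
\[
R_N-R_{N'}=2\beta\,\mathrm I_N+\mathrm{II}_N+g\,\mathrm{III}_N,
\]
where
\begin{align*}
\mathrm I_N&=\int A(u_N)\cdot J(u_N)-\int A(u_{N'})\cdot J(u_{N'})-\int a^N\cdot J(P_Nu),\\
\mathrm{II}_N&=\|S^N(u)\|_{H^1}^2-\beta^2\Big(\int|A(u_N)|^2|u_N|^2-\int|A(u_{N'})|^2|u_{N'}|^2\Big),\\
\mathrm{III}_N&=\int:\!|u_N|^4\!:-\int:\!|u_{N'}|^4\!:\,,\qquad :\!|u_N|^4\!:\;=|u_N|^4-4\sigma_N|u_N|^2+2\sigma_N^2 .
\end{align*}

\subsection{Study of $\mathrm I_N$}

\begin{lemm}\label{lem.I}
We have $\|\mathrm I_N\|_{L^2(\dd\mu)}\lesssim N^{-1/4}$.
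\end{lemm}

\begin{proof}
Since $A$ is divergence free, $\int A\cdot J(u)=\int A\cdot\ov u\,Du$. We deduce
\begin{equation}\label{Isum}
\mathrm I_N=-i\sum_{\Gamma_N\setminus\Gamma_N'}\frac{k^\perp\cdot n_3}{|k|^2}\;\frac{g_{n_1}\ov{g_{n_2}}\,g_{n_3}\ov{g_{n_4}}}{\la n_1\ra\la n_2\ra\la n_3\ra\la n_4\ra}.
\end{equation}
Here $\Gamma_N$ is the set of $(n_1,\dots,n_4)$ such that
\[
k:=n_1-n_2=n_4-n_3\ne0,\qquad N'<\max_j|n_j|\le N,
\]
and $\Gamma'_N$ is the subset on which $|n_1|,|n_2|\le N'<|n_3|,|n_4|$ and $|k|\le\sqrt N$.

$\bullet$ \emph{Paired frequencies.} As $k\ne0$, the only possible pairing is $n_1=n_4$, $n_2=n_3$. It does not occur in $\Gamma_N'$. Its contribution is
\[
-i\sum_{\substack{n_1\ne n_2\\N'<\max(|n_1|,|n_2|)\le N}}\frac{n_1^\perp\cdot n_2}{|n_1-n_2|^2}\;\frac{|g_{n_1}|^2|g_{n_2}|^2}{\la n_1\ra^2\la n_2\ra^2}.
\]
This sum is zero, because it changes sign when $n_1$ and $n_2$ are exchanged.

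$\bullet$ \emph{Unpaired frequencies.} The remaining monomials in \eqref{Isum} are orthogonal in $L^2(\dd\mu)$, up to the exchanges $n_1\leftrightarrow n_3$ and $n_2\leftrightarrow n_4$. Moreover $|k^\perp\cdot n_3|=|k^\perp\cdot n_4|\le|k|\la n_4\ra$. Therefore
\[
\|\mathrm I_N\|_{L^2(\dd\mu)}^2\lesssim\sum_{\Gamma_N\setminus\Gamma_N'}\frac1{|k|^2\la n_1\ra^2\la n_2\ra^2\la n_3\ra^2}.
\]
We fix $k$, sum in $n_1$ by Lemma \ref{lem.sum} with a small $\delta$, and distinguish three regions.

If $\max(|n_1|,|n_2|)>N'$, we get $N^{\delta-2}\sigma_N\sum_{0<|k|\le2N}|k|^{-2}\lesssim N^{-1}$.

If $|k|>\sqrt N$, we get $\sigma_N\sum_{|k|>\sqrt N}|k|^{\delta-4}\lesssim N^{-1/2}$.

Otherwise, since we are outside $\Gamma_N'$, exactly one of $|n_3|$, $|n_4|$ exceeds $N'$. Then $\big||n_3|-N'\big|\le\sqrt N$. There are $O(N^{3/2})$ such $n_3$, so we get $N^{-1/2}\sum_{k\neq0}|k|^{\delta-4}\lesssim N^{-1/2}$.
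\end{proof}

\subsection{Study of $\mathrm{II}_N$}

\begin{lemm}\label{lem.II}
We have $\|U_N\|_{L^2(\dd\mu)}+\|\mathrm{II}_N\|_{L^2(\dd\mu)}\lesssim N^{-1/5}$.
\end{lemm}

\begin{proof}
Write $A=A(u_{N'})$ and $\widetilde A=A(u_N)$. Since $A(u_N)=\nabla^\perp\Delta^{-1}\rho_N$, estimate \eqref{rho} shows that $A$ and $\widetilde A$ are bounded in $L^p(\dd\mu;H^{3/4})$, and that their difference is $O(N^{-\theta})$ in this space, for all $p<\infty$ and $\theta<\frac14$.

$\bullet$ We first estimate $U_N$. Condition on $u_{N'}$, and let $\mathcal S=\{N'<|n|\le N\}$. Then $\|S^N\|_{H^1}^2=\|B\gamma\|_2^2$, where $\gamma=\sum_{n\in\mathcal S}g_ne^{in\cdot x}$ and
\[
B=2\beta\,(1-\Delta)^{-1/2}P_N\,(a^N_+\cdot D)\,(1-\Delta)^{-1/2}P_N .
\]
The operator $B$ has rank $O(N^2)$, and
\[
\|B\|_{L^2\to L^2}\lesssim N^{-1}\|a^N_+\|_\infty\lesssim N^{-7/8}\|A\|_{H^{3/4}}.
\]
Hence the conditional variance of $\|B\gamma\|_2^2$, which equals $\|B^*B\|_{\mathrm{HS}}^2$, is $O(N^{-3/2}\|A\|_{H^{3/4}}^4)$. The conditional mean is
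\[
\|B\|_{\mathrm{HS}}^2=4\beta^2\sum_{k\succ0}\ \sum_{n,\,n+k\in\mathcal S}\frac{|\wh{a^N}(k)\cdot n|^2}{\la n\ra^2\la n+k\ra^2}.
\]
Recall that $|k|\le\sqrt N$. In the inner sum we replace $\la n+k\ra$ by $\la n\ra$, and then drop the condition $n+k\in\mathcal S$, which adds $O(N^{3/2})$ points. The total error is $O(N^{-1/2}|\wh{a^N}(k)|^2)$. The set $\mathcal S$ is invariant under the rotation by $\pi/2$, so that for every $z\in\mathbb C^2$
\[
\sum_{n\in\mathcal S}\frac{|z\cdot n|^2}{\la n\ra^4}=\frac{|z|^2}2\sum_{n\in\mathcal S}\frac{|n|^2}{\la n\ra^4}=\frac{|z|^2}{2}\big(\tau_N+O(N^{-2})\big).
\]
Since $\sum_{k\succ0}|\wh{a^N}(k)|^2=\frac12\|a^N\|_2^2$, we arrive at
\[
\|B\|_{\mathrm{HS}}^2=\beta^2\big(\tau_N+O(N^{-1/2})\big)\|a^N\|_2^2 .
\]
Finally $\tau_N\lesssim1$ and $0\le\|A\|_2^2-\|a^N\|_2^2\le N^{-3/4}\|A\|_{H^{3/4}}^2$. Thus $\|U_N\|_{L^2(\dd\mu)}\lesssim N^{-1/2}$.

$\bullet$ Using $|u_N|^2=\sigma_N+\rho_N$, we write
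\[
\mathrm{II}_N=U_N-\beta^2\sigma_N\big(\|\widetilde A\|_2^2-\|A\|_2^2\big)-\beta^2\Big(\int|\widetilde A|^2\rho_N-\int|A|^2\rho_{N'}\Big).
\]
By \eqref{prod}, the form $\int f_1f_2f_3$ is bounded on $H^{3/4}\times H^{3/4}\times H^{-1/4}$. By \eqref{rho} and the H\"older inequality, the last two terms are therefore $O(N^{-\theta}\log N)$ in $L^2(\dd\mu)$, for every $\theta<\frac14$.
\end{proof}

It remains to consider $\mathrm{III}_N$. It is a sum of Wick monomials, which are orthogonal up to permutations. By symmetry and Lemma \ref{lem.sum},
\[
\|\mathrm{III}_N\|_{L^2(\dd\mu)}^2\lesssim\sum_{\substack{n_1-n_2=n_4-n_3\\N'<\max|n_j|\le N}}\ \prod_{j=1}^4\frac1{\la n_j\ra^2}\lesssim\sum_{|k|\le2N}N^{\delta-2}\la k\ra^{\delta-2}\lesssim N^{-1}.
\]
With Lemmas \ref{lem.I} and \ref{lem.II}, this proves Proposition \ref{prop.cauchy}.

\section{\texorpdfstring{Integrability of the density $G_N$}{Integrability of the density}}\label{Section4}

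In this section $\phi$ denotes a distribution with $X(\phi)\le X_0$. The constants may depend on $X_0,\eps,\beta,g,\kappa$. The key estimate is the following pointwise bound, in which the coefficient of $\|\xi\|_{H^1}^2$ is exactly the one allowed by Lemma \ref{lem.Borell}.

\begin{prop}\label{prop.dom}
Let $g<|\beta|$, and let $\eps$ be small enough. For every $X_0$ there is $C$ such that, if $X(\phi)+Y(\phi)\le X_0$, then for all $N\geq2$ and $\xi\in H^1$
\[
G_N(\phi+\xi)\le C\exp\big(\|\xi\|_{H^1}^2-\|\xi\|_{H^1}^{3/2}\big).
\]
\end{prop}

We prepare the proof with four deterministic lemmas. The first two control the shift.

\begin{lemm}\label{lem.S}
Let $\Theta\in E_N$, $u=\phi_N+\Theta$ and $M\in\D_N$. Then, with constants independent of $L$,
\begin{align}
\|a^M(u)\|_2&\lesssim\big(1+\|\Theta_{M'}\|_{H^{2\eps}}\big)^2,\label{aM}\\
\|S^M(u)\|_{H^1}&\lesssim M^\eps\big(1+\|\Theta_{M'}\|_{H^{2\eps}}\big)^2\big(1+\|P_M\Theta\|_{H^{1/2}}\big).\label{SM}
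\end{align}
\end{lemm}

\begin{proof}
We have $\|a^M(u)\|_2\lesssim\|\rho_{M'}(u)\|_{H^{-1}}$, and
\begin{equation}\label{rhoexp}
\rho_{M'}(u)=\rho_{M'}(\phi)+2\re\big(\ov{\phi_{M'}}\,\Theta_{M'}\big)+|\Theta_{M'}|^2 .
\end{equation}
So \eqref{aM} follows from \eqref{prod}. By the Bernstein inequalities, $\|\nabla P_M\phi\|_\infty\lesssim M^{1+\eps}$ and $\|a^M_+\|_\infty\lesssim M^{1/2}\|a^M\|_2$. Hence
\begin{align*}
\|S^M(u)\|_{H^1}&\lesssim M^{-1}\big(\|a^M_+\|_2\|\nabla P_M\phi\|_\infty+\|a^M_+\|_\infty\|\nabla P_M\Theta\|_2\big)\\
&\lesssim\|a^M\|_2\big(M^\eps+M^{1/2}\|P_M\Theta\|_2\big),
\end{align*}
which gives \eqref{SM}.
\end{proof}

\begin{lemm}\label{lem.apriori}
Let $\xi\in H^1$ and $y=2+\|\xi\|_{H^1}$. Put $\Theta=\xi_N+\Theta^N(\phi+\xi)$ and $u=\phi_N+\Theta$. If $m_N(u)\le\kappa$, then
\[
\|\Theta\|_{H^{s_0}}\lesssim y,\qquad\|\Theta\|_{H^{2\eps}}\lesssim y^{5\eps},\qquad\|S^M(u)\|_{H^1}\lesssim M^\eps y^{3/5}\quad(M\in\D_N).
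\]
\end{lemm}

\begin{proof}
Let $x=1+\|\Theta\|_{H^{s_0}}$ and $z=1+\|\Theta\|_{H^{2\eps}}$. The assumption on the mass gives
\[
\|\Theta\|_2^2=m_N(u)-m_N(\phi)-2\re\int\ov\phi\,\Theta\lesssim z .
\]
Interpolating between $L^2$ and $H^{s_0}$, we get
\[
z\lesssim z^{1/2}x^{2\eps/s_0},\qquad 1+\|\Theta\|_{H^{1/2}}\lesssim z^{1/2}x^{0.51}.
\]
In particular $z\lesssim x^{5\eps}$. As $\eps\le\frac1{200}$, estimate \eqref{SM} yields
\[
\|S^M(u)\|_{H^1}\lesssim M^\eps z^{5/2}x^{0.51}\lesssim M^\eps x^{3/5}.
\]
By \eqref{fix} we have $\Theta=\xi_N+S^{\le N}(u)$. Therefore
\[
x\lesssim y+x^{3/5}\sum_{M\in\D_N}M^{\eps-1/100}\lesssim y+x^{3/5}.
\]
Since $x$ is finite, $x\lesssim y$, and the three bounds follow.
\end{proof}

From now on, $y^{\theta+}$ stands for $y^{\theta+C\eps}$, where $C$ is an absolute constant which may increase a finite number of times. We will use the inequalities
\begin{equation}\label{GN}
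\|f\|_4^2\lesssim\|f\|_2\|f\|_{H^1},\quad\ \|A(f)\|_{H^1}\lesssim\|f\|_4^2,\quad\ \|A(f)\|_4\lesssim\|f\|_{8/3}^2\le\|f\|_2\|f\|_4 .
\end{equation}
The last one is the Hardy-Littlewood-Sobolev inequality. The next lemma says that, at frequencies which are polynomial in $y$, the free field is a lower order perturbation of the shift.

\begin{lemm}\label{lem.low}
Let $y\ge2$ and $K\le2y^{60}$. Let $\Theta\in E_K$ satisfy $\|\Theta\|_2\lesssim y^{0+}$ and $\|\Theta\|_{H^1}\lesssim y^{1+}$. Then
\[
|V_K(\phi+\Theta)-V(\Theta)|\lesssim y^{3/2+}.
\]
\end{lemm}

\begin{proof}
Write $\phi$ for $\phi_K$, and $u=\phi+\Theta$. The quantities $\sigma_K$, $\|\phi\|_\infty$ and $\|J(\phi)\|_{H^{-1}}$ are $O(y^{0+})$. The difference
\[
b=A(u)-A(\Theta)=\nabla^\perp\Delta^{-1}\big(|\phi|^2+2\re(\ov\phi\,\Theta)\big)
\]
satisfies $\|b\|_4\lesssim\|b\|_{H^1}\lesssim y^{0+}$. With \eqref{GN} we deduce
\[
\|\Theta\|_4+\|A(\Theta)\|_4+\|A(u)\|_4\lesssim y^{1/2+},\qquad\|A(u)\|_{H^1}\lesssim y^{1+}.
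\]

$\bullet$ Since $A(u)$ is divergence free, an integration by parts gives
\begin{multline*}
\int A(u)\cdot J(u)-\int A(\Theta)\cdot J(\Theta)\\
=\int b\cdot J(\Theta)+\int A(u)\cdot J(\phi)+2\int A(u)\cdot\im(\ov\phi\,\nabla\Theta).
\end{multline*}
The right hand side is bounded by a constant times
\[
\|b\|_4\|\Theta\|_4\|\nabla\Theta\|_2+\|A(u)\|_{H^1}\|J(\phi)\|_{H^{-1}}+\|A(u)\|_2\|\phi\|_\infty\|\nabla\Theta\|_2\lesssim y^{3/2+}.
\]

$\bullet$ The function $A(u)u-A(\Theta)\Theta=b\,\Theta+A(u)\phi$ is $O(y^{1/2+})$ in $L^2$, while $\|A(\Theta)\Theta\|_2\lesssim y^{1+}$. So the sextic terms differ by $O(y^{3/2+})$.

$\bullet$ Finally $\|\Theta\|_3^3\le\|\Theta\|_2\|\Theta\|_4^2\lesssim y^{1+}$, whence $\int|u|^4-\int|\Theta|^4=O(y^{1+})$. The Wick corrections are $O(y^{0+})$.
\end{proof}

The hypothesis $g<|\beta|$ enters only through the following lower bound. Inequalities of this type are well known on the plane, see \cite{LR,LS,ALN}.

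\begin{lemm}\label{lem.coer}
If $g<|\beta|$, there are $c\in(0,1)$ and $C>0$ such that for all $f\in H^1$
\[
H(f)\ge\frac{c\,\|\nabla f\|_2^2}{1+\|f\|_2^2}-C\|f\|_2^4 .
\]
\end{lemm}

\begin{proof}
Let $e=\|\nabla f-i\beta A(f)f\|_2$, $m=\|f\|_2^2$ and $g_+=\max(g,0)$. By \eqref{Bog} we have $\|f\|_4^4\le m^2+e^2/|\beta|$. Hence
\[
H(f)\ge\Big(1-\frac{g_+}{|\beta|}\Big)e^2-g_+m^2 .
\]
On the other hand, by \eqref{GN},
\[
\|\nabla f\|_2\le e+|\beta|\,\|A(f)\|_4\|f\|_4\lesssim e+m^{1/2}\|f\|_4^2\lesssim e+m^{1/2}(e+m).
\]
Thus $\|\nabla f\|_2^2\lesssim(1+m)(e^2+m^2)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.dom}]
Let $y,\Theta,u$ be as in Lemma \ref{lem.apriori}. We may assume that $m_N(u)\le\kappa$, since otherwise $G_N(\phi+\xi)=0$. It is then enough to bound $R_N(u)$ from above. Let $N_0$ be the power of $2$ in $[y^{60},2y^{60})$, and let $K=\min(N,N_0)$. Notice that $K\in\D_N$.

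$\bullet$ \emph{High frequencies.} By Corollary \ref{coro} and Lemma \ref{lem.apriori},
\[
|R_N(u)-R_K(u)|\lesssim y^6\sum_{M\in\D_N,\ M>N_0}M^{-1/10}\lesssim1 .
\]

$\bullet$ \emph{Low frequencies.} Put $S=S^{\le K}(u)$. Then $\Theta_K=\xi_K+S$, and Lemma \ref{lem.apriori} gives
\begin{equation}\label{sizes}
\|S\|_{H^1}\lesssim y^{3/5+},\qquad\|\Theta_K\|_2\lesssim y^{0+},\qquad\|\Theta_K\|_{H^1}\lesssim y^{1+}.
\end{equation}
Since $u_K=\phi_K+\xi_K+S$, definition \eqref{defR} reads
\[
R_K(u)=-2\re\la S,\phi\ra_{H^1}-2\re\la S,\xi\ra_{H^1}-\|S\|_{H^1}^2-V_K(\phi+\Theta_K).
\]
The second and third terms are $O(y^{8/5+})$. For the first one, let $M\in\D_K$ with $M\geq L$. Then
\[
\la S^M(u),\phi\ra_{H^1}=2\beta\int a^M_+\cdot\ov{P_M\phi}\,DP_M\phi+2\beta\int a^M_+\cdot\ov{P_M\phi}\,DP_M\Theta .
\]
By \eqref{GN} and \eqref{sizes}, $\|a^M_+\|_{H^1}\lesssim\|u_{M'}\|_4^2\lesssim y^{1+}$. By \eqref{aM}, $\|a^M_+\|_2\lesssim y^{0+}$. From the definition of $X$ we infer
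\[
|\la S^M(u),\phi\ra_{H^1}|\lesssim M^\eps\big(\|a^M_+\|_{H^1}+\|a^M_+\|_2\|\Theta_K\|_{H^1}\big)\lesssim y^{1+}.
\]
There are $O(\log y)$ values of $M$. Applying Lemma \ref{lem.low} to the last term, we obtain
\[
R_N(u)\le-V(\Theta_K)+Cy^{8/5+}=\|\nabla\Theta_K\|_2^2-H(\Theta_K)+Cy^{8/5+}.
\]

$\bullet$ \emph{Conclusion.} By \eqref{sizes}, $\|\nabla\Theta_K\|_2^2\le\|\xi\|_{H^1}^2+Cy^{8/5+}$. Lemma \ref{lem.coer} and \eqref{sizes} now provide an absolute constant $C_1$ and some $c\in(0,1)$ such that
\[
R_N(u)\le\big(1-c\,y^{-C_1\eps}\big)\|\xi\|_{H^1}^2+Cy^{8/5+C_1\eps}.
\]
We fix $\eps$ so that $2C_1\eps<\frac25$. Then the right hand side is at most $\|\xi\|_{H^1}^2-\|\xi\|_{H^1}^{3/2}+C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $X_0$ and a compact set $\mathcal G\subset\{X+Y\le X_0\}$ with $\mu(\mathcal G)\ge\frac12$. By Proposition \ref{prop.dom} and Lemma \ref{lem.Borell},
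\begin{equation}\label{dom}
\sup_{N\geq2}G_N\le C\exp\big(d^2-d^{3/2}\big)\in L^1(\dd\mu).
\end{equation}
We now show that $G_N$ converges a.s. Let $w$ be such that $X(w)+Y(w)<\infty$ and $\rho_N(w)$ converges in $H^{-1}$. By \eqref{fix}, the sequence $\|\Theta^{2^j}(w)\|_{H^{s_0}}$ is nondecreasing. Denote by $\Omega$ the set of such $w$ for which it is bounded.

$\bullet$ If $w\notin\Omega$, then $\|\Theta^N(w)\|_{H^{s_0}}\to\infty$. Lemma \ref{lem.apriori}, with $\phi=w$ and $\xi=0$, shows that $m_N(w+\Theta^N(w))>\kappa$ for large $N$. Hence $G_N(w)=0$ for large $N$. We set $G(w)=0$ and $\Theta(w)=0$.

$\bullet$ If $w\in\Omega$, the $\Theta^{2^j}(w)$ are the projections of some $\Theta(w)\in H^{s_0}$. By \eqref{fix} and \eqref{SM},
\begin{equation}\label{last}
\|P_N\Theta^N\|_{H^{s_0}}\lesssim N^{-1/200}\big(1+\|\Theta^{N'}\|_{H^{s_0}}\big)^2\big(1+\|P_N\Theta^N\|_{H^{s_0}}\big),
\end{equation}
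where $\Theta^1=0$. Thus $P_N\Theta^N\to0$, and $\Theta^N\to\Theta$ in $H^{s_0}$ along all the integers. It follows that
\[
m_N(w+\Theta^N)=m_N(w)+2\re\int\ov w\,\Theta^N+\|\Theta^N\|_2^2
\]
converges. By Corollary \ref{coro}, the sequence $R_{2^j}(w+\Theta)$ converges, and
\[
R_N(w+\Theta^N)-R_{N'}(w+\Theta)=(R_N-R_{N'})(w+\Theta^N)\longrightarrow0 .
\]
So $G_N(w)$ has a limit $G(w)$. Moreover, a.s.\ on $\Omega$, estimate \eqref{SM} holds for arbitrarily small $\eps$, which shows that $\Theta(w)\in H^s$ for all $s<1$.

By \eqref{dom}, $G_N\to G$ in $L^1(\dd\mu)$. Let $F$ be bounded and continuous on $H^{-s}$. By \eqref{chv} and dominated convergence,
\[
\int F\,\chi(m_N)\,e^{-V_N}\dd\mu\longrightarrow\int F\big(w+\Theta(w)\big)\,G(w)\,\dd\mu(w).
\]
In particular $Z_N\to Z=\int G\,\dd\mu<\infty$. The two lemmas below complete the proof.
\end{proof}

\begin{lemm}\label{lem.pos}
We have $Z>0$.
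\end{lemm}

\begin{proof}
The numbers $Z_N$ do not depend on $L$, hence neither does $Z$, and we are free to take $L$ large. Choose an open interval $I$ and $\eta>0$ such that $\chi>0$ on $I+[-\eta,\eta]$. By Lemma \ref{lem.X} there is $X_0$ such that the event $\{X\le X_0,\ m\in I\}$ has positive probability. This event does not depend on $L$, and on it \eqref{last} holds with a constant independent of $L$.

Recall that $P_N\Theta^N=0$ for $N<L$. If $L$ is large, an induction on the dyadic integer $N$, based on \eqref{last}, gives
\[
\|P_N\Theta^N\|_{H^{s_0}}\le CN^{-1/200},\qquad\|\Theta^N\|_{H^{s_0}}\le C'L^{-1/200}\le1 .
\]
Thus almost every $w$ in our event lies in $\Omega$, and $\lim m_N(w+\Theta^N)=m(w)+O(L^{-1/200})$. For $L$ large this limit belongs to $I+[-\eta,\eta]$, and then $G(w)>0$.
\end{proof}

\begin{lemm}
The measures $\nu$ and $\mu$ are mutually singular.
\end{lemm}

\begin{proof}
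In this proof $N$ runs over the powers of $2$. Put
\[
\ell_N(u)=\|u_N\|_{H^1}^2-\|u_N-S^{\le N}(u)\|_{H^1}^2,
\]
and consider the sets
\[
\mathcal N_1=\{u:\ \ell_N(u)\to+\infty\},\qquad\mathcal N_2=\{u:\ A(u_N)\to0\text{ in }L^2\}.
\]
Since $u\mapsto u-S^{\le N}(u)$ preserves volume, $\int e^{\ell_N}\dd\mu=1$. Fatou's lemma gives $\mu(\mathcal N_1)=0$. Next, the Fourier coefficient of $\lim\rho_N$ at $(1,0)$ is a.s.\ a nonconstant real affine function of $g_0$ when the other $g_n$ are fixed. Hence $\mu(\mathcal N_2)=0$. It suffices to show that $u=w+\Theta(w)$ belongs to $\mathcal N_1\cup\mathcal N_2$ for a.e.\ $w\in\Omega$.

For such $w$ and $u$, we have
\[
\ell_N(u)=2\re\la w,\Theta^N\ra_{H^1}+\|\Theta^N\|_{H^1}^2 .
\]
Each Fourier coefficient of $\Theta^N$ depends only on the earlier coefficients of $w$. Therefore $\exp\big(-\re\la w,\Theta^N\ra_{H^1}-\frac14\|\Theta^N\|_{H^1}^2\big)$ is a positive martingale under $\mu$, and it is a.s.\ bounded. Consequently
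\[
\ell_N(u)\ge\frac12\sum_{M\in\D_N}\|S^M(u)\|_{H^1}^2-C(w).
\]
By \eqref{rhoexp} and \eqref{prod}, $A(u_N)$ converges in $L^2$. If the limit is zero, then $u\in\mathcal N_2$. Otherwise, we use that $U_N(u)\to0$ by Corollary \ref{coro}, and that $\tau_N\to2\pi\log2$. This shows that $\|S^N(u)\|_{H^1}^2$ has a positive limit, so $u\in\mathcal N_1$.
\end{proof}

\section{Divergence above the self-dual coupling}\label{Section5}

We test the measure on a concentrated Jackiw-Pi vortex \cite{JP}. Shifting the field by a concentrated profile is the usual way to prove divergence, see \cite{LRS,BS,OSeT}.

\begin{lemm}\label{lem.profile}
Let $g>|\beta|$. There are $f^N\in E_N$ and $c>0$ such that $\|f^N\|_2$ converges, $\|f^N\|_{H^{-1}}\to0$, $\|f^N\|_{H^1}\lesssim N$, and $H(f^N)\le-cN^2$ for large $N$.
\end{lemm}

\begin{proof}
For $q\in H^1(\R^2)$, let
\[
\mathcal E(q)=\int_{\R^2}\big(|\nabla q-i\beta\mathcal Aq|^2-g|q|^4\big)\dd x,\qquad\mathcal A=\frac{x^\perp}{2\pi|x|^2}*|q|^2 .
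\]
For $q_*=2|\beta|^{-1/2}(1+|x|^2)^{-1}$ we have $\mathcal A=2|\beta|^{-1}x^\perp(1+|x|^2)^{-1}$. Hence $|\beta\mathcal A|\,q_*=|\nabla q_*|$, and
\[
\mathcal E(q_*)=2\int_{\R^2}|\nabla q_*|^2\dd x-g\int_{\R^2}q_*^4\,\dd x=\frac{16\pi}{3\beta^2}\big(|\beta|-g\big)<0 .
\]
By the analogue of \eqref{GN} on the plane, $\mathcal E$ is continuous on $H^1(\R^2)$. Moreover $\mathcal E(\lambda q(\lambda\,\cdot))=\lambda^2\mathcal E(q)$. So there is a smooth function $F$, compactly supported in the unit disc, such that $q(x)=\int_{\R^2} F(\zeta)e^{ix\cdot\zeta}\dd\zeta$ satisfies $\mathcal E(q)<0$. We take
\[
f^N(x)=\frac1N\sum_{n\in\Z^2}F(n/N)\,e^{in\cdot x}.
\]
The first three properties are immediate. The Fourier coefficients of $|f^N|^2$ and of $A(f^N)f^N$ at $n$ are Riemann sums, of mesh $1/N$, for the convolution integrals which give the corresponding Fourier transforms on the plane at $n/N$. They converge uniformly in $n$, because $F$ is smooth and the symbol $\zeta^\perp/|\zeta|^2$ has an integrable singularity. They vanish for $|n|>3N$. By the Plancherel formula, $N^{-2}H(f^N)\to(2\pi)^{-2}\mathcal E(q)<0$.
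\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $f=f^N$ and $m_*=\lim\|f^N\|_2^2$. By the Cameron-Martin formula,
\[
Z_N=\int\chi\big(m_N(w+f)\big)\exp\Big(-V_N(w+f)-\|f\|_{H^1}^2-2\re\la w,f\ra_{H^1}\Big)\dd\mu(w).
\]
Since $\|f\|_{H^{-1}}\to0$, we have $m_N(w+f)\to m(w)+m_*$ in probability. Also, $\la w,f\ra_{H^1}$ has variance $O(N^2)$. By Lemma \ref{lem.X}, there are therefore $X_0$ and $c_0>0$ such that, for large $N$, the conditions
\[
X(w)\le X_0,\qquad\chi\big(m_N(w+f)\big)\ge c_0,\qquad|\la w,f\ra_{H^1}|\le N^{3/2}
\]
hold simultaneously with probability at least $c_0$. On this event we apply Lemma \ref{lem.low} with $K=y=N$ and $\eps$ small. We obtain
\[
Z_N\ge c_0^2\exp\big(-H(f)-CN^{7/4}\big),
\]
and we conclude by Lemma \ref{lem.profile}.
\end{proof}

\appendix
\section{Appendix}

\subsection{Hamiltonian structure of \eqref{CSS}}

Let $\mathcal J=J(u)-\beta A|u|^2$. A variation $\delta u$ changes the vector potential by $\delta A=\nabla^\perp\Delta^{-1}\delta|u|^2$. The resulting contribution to the variation of $H$ is
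\[
-2\beta\int\delta A\cdot\mathcal J=2\beta\int\big(\Delta^{-1}\curl\mathcal J\big)\,\delta|u|^2=\int A_0\,\delta|u|^2 .
\]
Hence
\[
\frac{\delta H}{\delta\ov u}=-(\nabla-i\beta A)^2u+A_0u-2g|u|^2u,
\]
and \eqref{CSS} is the Hamiltonian equation $i\partial_tu=\delta H/\delta\ov u$.

\subsection{Invariance of $\nu_N$ under a truncated flow}

The Wick ordered Galerkin approximation of \eqref{CSS} is
\begin{equation}\label{ODE}
i\partial_tu=-\Delta(u-u_N)+\Pi_N\Big(\frac{\delta H}{\delta\ov u}(u_N)\Big)+4g\sigma_Nu_N .
\end{equation}

\begin{prop}\label{prop.inv}
Equation \eqref{ODE} has a global flow on $H^{-s}(\T^2)$, $s>0$, and this flow preserves $\nu_N$.
\end{prop}

\begin{proof}
The low and the high modes are decoupled. On $E_N$, \eqref{ODE} is the Hamiltonian system associated with $\|\nabla u_N\|_2^2+V_N(u)$. This function is invariant under $u\mapsto e^{i\theta}u$, so $\|u_N\|_2$ is conserved and the flow is global. The density of $\nu_N$ on $E_N$ is a function of the two conserved quantities, and the Lebesgue measure is preserved by the Liouville theorem. Each high mode is multiplied by a deterministic phase, which does not change its Gaussian law.
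\end{proof}

\end{document}
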